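\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title{Non-uniqueness for the Hard-Sphere Boltzmann Equation\\ with Smooth Data and Bounded Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Cauchy problem for a gas of hard spheres,
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_0,\qquad x\in\R^2\times\T,\quad v\in\R^3,
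\end{equation}
among solutions whose velocity moment of order $s$ is bounded in space and time:
\begin{equation}\label{mom}
\sup_{t,x}\int_{\R^3}(1+|v|^2)^{s/2}F(t,x,v)\,dv<\infty .
\end{equation}
For every $s<3$ we construct a $C^\infty$ datum, compactly supported in $x$ and with all derivatives bounded, from which two different bounded solutions start. Both satisfy (\ref{mom}) and conserve mass, momentum and energy. In particular, uniform bounds on the mass, energy and entropy densities do not imply uniqueness. The range of $s$ is sharp, since a solution satisfying (\ref{mom}) with $s=3$ is unique.
\end{abstract}

\numberwithin{equation}{section}

\section{Introduction and Formulation}

In the Boltzmann equation (\ref{B}), $F(t,x,v)\geq0$ is the density of particles with position $x$ and velocity $v$ at time $t$. Two hard spheres with velocities $v,v_*$ leave a collision with velocities
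\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \sigma\in S^2 .
\]
Let $d\sigma$ be the uniform probability measure on $S^2$. The collision operator is $Q(F,F)=Q^+(F,F)-\nu[F]F$, where $\nu[F](v)=\int|v-v_*|F(v_*)\,dv_*$ and the symmetric bilinear form $Q^+$ is defined by
\begin{equation}\label{weak}
\int Q^+(f,g)\,h\,dv=\iiint|v-v_*|f(v)g(v_*)h(v')\,d\sigma dv_*dv .
\end{equation}
If $E(v,v_1)$ denotes the plane through $v$ orthogonal to $v_1-v$, Carleman's formula \cite{Ca} reads
\begin{equation}\label{carleman}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v_1)}{|v-v_1|}\Big(\int_{E(v,v_1)}g\Big)dv_1 .
\end{equation}
We write $\jv=(1+|v|^2)^{1/2}$ and $\cT=\partial_t+v\cdot\nabla_x$. By a \emph{solution} on $[0,T]$ we mean a non-negative $F\in C([0,T];L^1_{x,v})$ that satisfies (\ref{B}) in the sense of distributions, together with
\[
\sup_{t,x}\int\jv^2F\,dv<\infty,\qquad \iint|v|^2F(t)\,dxdv\leq\iint|v|^2F_0\,dxdv<\infty .
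\]
All suprema are essential suprema. The gain and loss terms of a solution belong to $L^\infty_tL^1_{x,v}$. Hence no renormalization is needed, and the equation can be integrated along almost every characteristic.

The question addressed here is how many bounded moments make a solution unique. The answer is the following.

\begin{theorem}\label{main}
\textup{(i)} Let $2<s<3$. There are $T>0$ and a non-negative $C^\infty$ datum $F_0$, compactly supported in $x$, with
\begin{equation}\label{datanorm}
\sup_{x,v}\jv^s|\partial_{x,v}^kF_0|+\int\jv^s\sup_x|\partial_{x,v}^kF_0|\,dv<\infty\quad\text{for every multi-index }k,
\end{equation}
such that (\ref{B}) has two solutions $F^\flat$ and $F^\sharp$ on $[0,T]$ which differ on every interval $(0,t)$. Both conserve mass, momentum and energy, and both satisfy
\begin{equation}\label{solnorm}
\sup_{t,x,v}\jv^sF+\sup_{t,x}\int\jv^sF\,dv<\infty .
\end{equation}

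\textup{(ii)} If a solution $F$ satisfies $\int_0^T\sup_x\int\jv^3F\,dv\,dt<\infty$, then it is the only solution on $[0,T]$ with its initial datum.
\end{theorem}

\begin{remark}
By (\ref{solnorm}), the mass, energy and entropy densities of both solutions are uniformly bounded. The datum can be taken arbitrarily close to a fixed $C_c^\infty$ function in any finite number of the norms (\ref{datanorm}). The solutions do not depend on $x_3$, so they also solve the equation for $x\in\R^3$. Our proof needs an unbounded direction as well as a periodic one: it gives no example on $\T^3$, and none of finite total energy on $\R^3$. We do not claim that the solutions are smooth for $t>0$.
\end{remark}

For the spatially homogeneous equation, Mischler and Wennberg \cite{MW} proved that finite mass and energy suffice for uniqueness among solutions whose energy does not increase. The homogeneous examples of non-uniqueness \cite{We} have increasing energy. The natural inhomogeneous counterpart of the Mischler--Wennberg theorem would be uniqueness under bounded mass and energy densities. Theorem \ref{main} shows that it is false, even for smooth data, and that one full additional moment is required. Part (ii) is a form of the weak--strong uniqueness principle of Lions \cite{Li}, and we prove it only to exhibit the threshold. The new result is part (i).

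The closest earlier results are the recent preprints \cite{O1,O2}. They construct two renormalized solutions, in the sense of DiPerna and Lions \cite{DL}, with the same datum on $\T^3$. In \cite{O2} these solutions are global and obey all local conservation laws. The datum there is singular: it contains cold jets whose density is of order $1/r$ at each small scale $r$, so that the collision frequency is unbounded near $t=0$ even for slow particles. This leaves open the case of bounded or smooth data, and the case of solutions with bounded density. In our example the datum is uniformly smooth, and both solutions satisfy $\nu[F]\leq C\jv$. As in \cite{O1,O2}, the second solution is a limit of solutions with a vanishing seed, which is amplified by an infinite sequence of streams. The amplifier, however, has to be of a different kind, because our streams are almost transparent.

The datum consists of a fixed cloud of slow gas and a sequence of dilute beams, which pass beside the cloud in the periodic direction. Suppose that a beam has speed $V$ and density $\rho$. A particle of speed $u\ll V$ that crosses it scatters about $\rho V/u$ beam particles. Each of these may enter the cloud and start a cascade of collisions, which produces nearly $(V/u)^2$ particles of speed $u$. This count is familiar from the theory of sputtering \cite{Si}. The gain of the loop is therefore nearly $\rho(V/u)^3$, and the loop takes a time of order $1/u$. If the third moments $\rho V^3$ are unbounded along the sequence, we get amplifiers that are arbitrarily fast, although their lower moments tend to zero. In $F^\sharp$, each beam is set off by the particles that the next faster one has left in the cloud. We also give each beam a transverse velocity, which carries it away from the cloud and from the slower beams. In $F^\flat$, each beam escapes before any appreciable number of particles has reached it.

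The main difficulty is to bound the solutions in $L^\infty_x$ while the beams are being scattered. We work in a weighted $L^1_vL^\infty_x$ space, as in \cite{AEP,GMM}. In our setting the linear gain operator is a contraction only for weights of order greater than three, and the datum does not belong to such a space. We use a weight whose order is slightly above three, except on a sparse sequence of velocity shells. On these shells we apply Duhamel's formula twice and bound the solution by an integral norm, at the cost of a power of the speed. This device goes back to Vidav \cite{Vi} and Guo \cite{Gu}, and it is used with a similar polynomial loss in \cite{GJ}.

Uniqueness for large data is known under Gaussian decay in $v$ \cite{KS,AMUXY}. Near a global Maxwellian on the torus it holds in $L^1_vL^\infty_x(\jv^s)$ for every $s>2$ \cite{GMM}. Our datum belongs to the same type of space, but it contains vacuum. For rough data, failure of uniform continuity of the solution map was proved in \cite{CGSZ,CSZ}. For the equation without cutoff, the mass, energy and entropy densities are known to control the regularity of solutions \cite{IS}.

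The datum is defined in Section 2. Section 3 contains two $L^1$ estimates, the second of which proves part (ii). In Section 4 we bound the approximate solutions uniformly. Section 5 treats the approximations without a seed, and Section 6 those with a seed. The two limits are taken in Section 7. The letters $C$ and $c$ stand for positive constants that may depend on $s$, but not on $T$, on the speeds $V_j$, or on the number of beams.

\section{The Initial Datum}

All functions constructed below are independent of $x_3$. We therefore write $x\in\R^2$ and $v=(\bar v,v_3)$, so that $\cT=\partial_t+\bar v\cdot\nabla_x$. With $\nu=\nu[F]$, Duhamel's formula is
\begin{equation}\label{duhamel}
\begin{split}
F(t,x,v)&=e^{-\int_0^t\nu}F_0(x-t\bar v,v)+\cD Q^+(F,F),\\
\cD g(t,x,v)&=\int_0^te^{-\int_{t-\tau}^t\nu}\,g(t-\tau,x-\tau\bar v,v)\,d\tau,
\end{split}
\end{equation}
where $\nu$ is integrated along the characteristic through $(t,x,v)$. Fix $2<s<3$ and put
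\[
\delta=\frac{3-s}{2000},\qquad\alpha=2-\delta,\qquad p=\frac4\delta .
\]

We first choose the size of the cloud. For $\omega,\sigma\in S^2$ let
\[
\gamma=\frac{|\omega+\sigma|}2,\qquad\omega'=\frac{\omega+\sigma}{|\omega+\sigma|}.
\]
Under $d\sigma$, the variable $\gamma=\omega\cdot\omega'$ has density $2\gamma$ on $[0,1]$, and $\omega'$ has density $(\omega\cdot\omega')_+/\pi$ with respect to surface measure. For a collision with $\omega=v/|v|$ and $|v_*|\leq1$ we have
\begin{equation}\label{cold}
\big|v'-|v|\gamma\omega'\big|\leq1 .
\end{equation}
The next lemma says that in a large cloud at rest a collision increases the sum of $|v|^\alpha$ over the moving particles, even after the loss through the boundary is counted.

\begin{lemma}\label{onestep}
There are $R\geq10$, $\theta>1$ and $0<\eta<1/10$ with the following property. Let
\[
\phi(x,\omega)=\big(R^2-|x+(\alpha+2)\bar\omega|^2\big)_+,\qquad
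\Sigma=\{\sigma:\ 2\eta\leq\gamma\leq1-\eta,\ |\omega_3'|\geq2\eta\}.
\]
Then, whenever $\phi(x,\omega)>0$,
\begin{equation}\label{subsol}
2\int_\Sigma\int_0^{1/\eta}\gamma^\alpha e^{-\ell}\phi(x+\ell\bar\omega',\omega')\,d\ell d\sigma\geq\theta\phi(x,\omega)+\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
The measure $2\gamma^\alpha e^{-\ell}d\ell d\sigma$ on $(0,\infty)\times S^2$ has mass $4/(\alpha+2)>1$. Let $\mathbb E$ be the expectation for the normalized measure, so that $\mathbb E\omega'=\frac{\alpha+2}{\alpha+3}\omega$. Put
\[
Y=x+(\alpha+2)\bar\omega,\qquad \xi=(\ell+\alpha+2)\bar\omega'-(\alpha+2)\bar\omega,\qquad d=R^2-|Y|^2>0 .
\]
Then $\mathbb E\xi=0$ and $\mathbb E|\xi|^2\leq C$. Since $\omega'$ has a bounded density, $\mathbb E|Y\cdot\xi|\geq c|Y|$. These constants do not depend on $R$. The function $\phi'=\phi(x+\ell\bar\omega',\omega')=(d-2Y\cdot\xi-|\xi|^2)_+$ thus satisfies
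\[
\mathbb E\phi'\geq d-C,\qquad\mathbb E\phi'\geq\mathbb E(-2Y\cdot\xi)_+-C\geq c|Y|-C .
\]
Fix $1<\theta<4/(\alpha+2)$. We use the first bound if $d\geq\sqrt R$, and the second otherwise, in which case $|Y|\geq R/2$. For large $R$, both give $\frac4{\alpha+2}\mathbb E\phi'\geq\theta d+1$. Restricting the integral to $\sigma\in\Sigma$ and $\ell\leq1/\eta$ costs at most $CR^2\eta$, which is less than $1/2$ for small $\eta$.
\end{proof}

Set $R_1=R+6$ and $R_2=R_1+13$. Choose $A\in C_c^\infty(\{|x|<R_1\})$ with $0\leq A\leq1$ and $A=1$ for $|x|\leq R+5$. Let $\chi(x)$ and $M(v)$ be smooth probability densities supported in the unit balls of $\R^2$ and $\R^3$. The cloud is $A(x)M(v)$.

The speed $V_1$ is a large number, which will be chosen last. Define $V_j=V_1^{p^{j-1}}$ for $j\geq0$, and
\begin{equation}\label{param}
w_j=V_j^{3\delta},\qquad u_j=V_j^{4\delta},\qquad\Lambda_j=V_j^{5\delta},\qquad\rho_j=\frac{\Lambda_j^3}{V_j^3},\qquad a_j=2^{-j}.
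\end{equation}
Note that $V_{j-1}=V_j^{\delta/4}$. Moreover, $2^j$ is smaller than any given positive power of $V_j$, for all $j\geq1$, once $V_1$ is large. The $j$-th beam and the $n$-th seed are
\begin{align*}
B_j(x,v)&=\rho_j\,\chi\Big(\frac{x-x_j}{a_j}\Big)M(v-U_j),\qquad x_j=(R_1+10-10a_j,\,0),\quad U_j=(w_j,0,2V_j),\\
S_n(x,v)&=V_n^{-1}\chi(x)M(v-2u_ne_3).
\end{align*}
We define
\begin{equation}\label{datum}
F_0=AM+\sum_{j\geq1}B_j,\qquad F_0^n=AM+\sum_{j=1}^nB_j .
\end{equation}
The first sum is locally finite in $v$. Since $\rho_jV_j^s\leq V_j^{-\delta}$, the datum $F_0$ satisfies (\ref{datanorm}). Both $F_0^n$ and $F_0^n+S_n$ converge to $F_0$ in each of these norms.

We shall use the classical local theory \cite{KS} in the following form. If $0<\beta\leq2$ and $0\leq F(0)\leq Ke^{-\beta(|x|^2+|v|^2)}$, there is a solution with
\begin{equation}\label{local}
F\leq CKe^{-\frac\beta2(|x|^2+|v|^2)}\qquad\text{for }0\leq t\leq\frac{c_\beta}{1+K}.
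\end{equation}
Indeed, with $\beta(t)=\beta-C_\beta(1+K)t$, the function $Ke^{\beta}e^{-\beta(t)(1+|x|^2+|v|^2)}$ is a supersolution of $\cT F=Q^+(F,F)$, and it starts the Kaniel--Shinbrot iteration. We call a solution \emph{Gaussian} if it is bounded by some Gaussian in $(x,v)$ on its time interval. Such solutions conserve mass, momentum and energy, and they are unique by Lemma \ref{stab} below.

\section{$L^1$ Estimates}

The first lemma is a Povzner-type estimate \cite{Po}. Its constant is uniform over the truncated weights that we need later.

\begin{lemma}\label{povzner}
Let $\Phi\geq0$ be convex and $C^1$ on $[0,\infty)$, with $\Phi(0)=0$ and $\Phi'(2e)\leq C_0\Phi(e)/e$ for $e>0$. If $F$ is a Gaussian solution with $\sup_{t,x}\int\jv^2F\,dv\leq C_1$, then
\[
\iint F(t)\Phi(\jv^2)\,dxdv\leq e^{2C_0C_1t}\iint F(0)\Phi(\jv^2)\,dxdv .
\]
\end{lemma}

\begin{proof}
Let $e=\jv^2$ and $e_*=\langle v_*\rangle^2$. By symmetry we may integrate over $e_*\leq e$. There $|v-v_*|\leq2e$, and by convexity
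\[
\Phi(\langle v'\rangle^2)+\Phi(\langle v_*'\rangle^2)-\Phi(e)-\Phi(e_*)\leq\Phi(e+e_*)-\Phi(e)\leq C_0e_*\Phi(e)/e .
\]
The lemma follows from (\ref{weak}) and Gronwall's inequality.
\end{proof}

The second lemma is a stability estimate of the type found in \cite{Ar,Li}, with a free velocity scale $\lambda$. It holds also for functions that depend on $x_3$.

\begin{lemma}\label{stab}
Let $\lambda\geq1$ and $\varphi=\lambda^2+|v|^2$. Let $F$ be a solution. Let $\bar F\geq0$ satisfy $\cT\bar F=Q(\bar F,\bar F)+S$ and $\bar F(0)=F(0)$, where $\bar F\varphi\in L^\infty_tL^1_{x,v}$ and $S\varphi\in L^1_{t,x,v}$. Assume that $\iint F(t)\varphi\leq\iint\bar F(t)\varphi$ for all $t$, and that
\[
\Gamma(t)=\lambda^{-2}\sup_x\int(\lambda+|v|)^3\bar F\,dv
\]
is integrable on $[0,T]$. Then
\[
\sup_{t\leq T}\iint|F-\bar F|\varphi\,dxdv\leq2\exp\Big\{2\int_0^T\Gamma\,dt\Big\}\int_0^T\!\!\iint|S|\varphi\,dxdvdt .
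\]
\end{lemma}

\begin{proof}
Write $F-\bar F=h_+-h_-$ for the decomposition into positive and negative parts. Since $F\geq\bar F-h_-\geq0$, we have $Q^+(\bar F,\bar F)-Q^+(F,F)\leq2Q^+(\bar F,h_-)$. Where $h_->0$, we also have $\nu[F]F-\nu[\bar F]\bar F\leq\nu[h_+]\bar F-\nu[\bar F]h_-$. Hence
\[
\cT h_-\leq2Q^+(\bar F,h_-)-\nu[\bar F]h_-+\nu[h_+]\bar F+|S| .
\]
Now $|v-v_*|\varphi(v_*)\leq\lambda^{-2}(\lambda+|v_*|)^3\varphi(v)$ and $h_-\leq\bar F$. Thus every term on the right is integrable against $\varphi$. Using $2\int\varphi(v')d\sigma=\varphi(v)+\varphi(v_*)$, we obtain
\begin{align*}
\frac d{dt}\iint h_-\varphi&\leq\iiint|v-v_*|\,|F-\bar F|(v)\,\bar F(v_*)\varphi(v_*)\,dv_*dvdx+\iint|S|\varphi\\
&\leq\Gamma\iint|F-\bar F|\varphi+\iint|S|\varphi .
\end{align*}
By assumption $\iint|F-\bar F|\varphi\leq2\iint h_-\varphi$, and Gronwall's inequality applies.
\end{proof}

\section{$L^\infty$ Estimates for the Approximate Solutions}

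For $0\leq t\leq1/2$ define $W\geq1$ by
\[
W^2=1+|x|^2-2t\,x\cdot\bar v+|v|^2 .
\]
Then $W^2$ is a collision invariant, $\cT W^2=-2t|\bar v|^2\leq0$, and $W^2$ differs from $1+|x|^2+|v|^2$ by at most $t(|x|^2+|v|^2)$. The goal of this section is the following uniform bound.

\begin{prop}\label{upper}
Let $0<\varepsilon<1$. If $T$ is small enough and $V_1$ is large enough, then for every $n\geq1$ the Gaussian solution $F$ with datum $F_0^n$ or $F_0^n+S_n$ exists on $[0,T]$ and satisfies
\begin{gather}
\jv^sF\leq C,\qquad\int\jv^sF\,dv\leq C,\label{up1}\\
F\leq Ce^{-W^2/V_n^2},\label{up2}\\
\nu[F]\leq(1+\varepsilon)(1+|v|),\qquad F\geq(1-\varepsilon)M(v)\ \text{ for }|x|\leq R+4 .\label{up3}
\end{gather}
\end{prop}

Let $F$ be such a solution on an interval $[0,T']$ with $T'\leq T$. For $K>0$ put
\[
\psi=\min\{W^2/V_n^2,\,K\},\qquad f=e^\psi F,\qquad G=(f-AM)_+ .
\]
The function $\psi$ is non-negative, it does not increase along characteristics, and $\psi(v)\leq\psi(v')+\psi(v_*')$. Therefore (\ref{duhamel}) gives
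\begin{equation}\label{fineq}
f\leq f(0,x-t\bar v,v)+\cD Q^+(f,f),
\end{equation}
where $\cD$ is still formed with $\nu=\nu[F]$. Note that $\psi(0)\leq C$ on the support of the datum.

Let $P_j=V_j^{1/100}$. We define a weight $m$ on $[1,\infty)$ by $m(1)=1$ and
\[
\frac{rm'(r)}{m(r)}=\begin{cases}s&\text{if }P_j\leq r\leq P_j^2\text{ for some }1\leq j\leq n,\\ 3+\delta&\text{otherwise.}\end{cases}
\]
Then $r^s\leq m(r)\leq r^4$ and $m(\lambda r)\leq\lambda^4m(r)$ for $\lambda\geq1$. Since $(3-s)/100=20\delta$, we also have
\begin{equation}\label{mV}
m(V_j)\leq V_j^{3-19\delta},\qquad\rho_jm(V_j)\leq V_j^{-4\delta}\qquad(1\leq j\leq n).
\end{equation}
The norm we use is
\[
\|g\|=\int_{\R^3}\ \sup_{t\leq T',\,x}\ m(W)|g(t,x,v)|\,dv .
\]
In this section $o(1)$ denotes a quantity that tends to zero as $T\to0$ and $V_1\to\infty$, uniformly in $n$, $K$ and $T'$. Proposition \ref{upper} rests on two lemmas.

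\begin{lemma}\label{majorant}
There is $\theta_1<1$ such that, if $\|G\|\leq1$, then
\[
\|G\|\leq\theta_1\|G\|+C\|G\|^2+o(1).
\]
\end{lemma}

\begin{lemma}\label{pointwise}
If $\|G\|\leq1$ and $T$ is small, then $\jv^sf\leq C$.
\end{lemma}

Both proofs use the following consequences of $\|G\|\leq1$. Since $F\leq f\leq AM+G$,
\begin{equation}\label{conseq}
\int\jv^sf\,dv\leq C,\qquad\nu\leq(1+C\|G\|)(1+|v|).
\end{equation}
Keeping only the first term of (\ref{duhamel}), we then get
\begin{equation}\label{cloud}
F\geq e^{-Ct}A(x-t\bar v)M(v)\geq(A(x)-CT)M(v).
\end{equation}

\begin{proof}[Proof of Proposition \ref{upper}]
A Gaussian solution is Lipschitz along characteristics, with a Gaussian bound on the Lipschitz constant. Hence $\|G\|$ and $\sup\jv^sf$ are finite and continuous in $T'$. At $T'=0$ we have $\|G\|=o(1)$ by (\ref{mV}). Lemma \ref{majorant} and a continuity argument show that $\|G\|=o(1)$ as long as the solution exists in $[0,T]$. Now (\ref{up1}) and (\ref{up3}) follow from (\ref{conseq}), (\ref{cloud}) and Lemma \ref{pointwise}. Letting $K\to\infty$ in Lemma \ref{pointwise} gives (\ref{up2}). By (\ref{up2}) and (\ref{local}), the solution extends to all of $[0,T]$.
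\end{proof}

\subsection{The weighted norm: Proof of Lemma \ref{majorant}}

Inserting $f\leq AM+G$ into (\ref{fineq}), we find
\begin{equation}\label{Gineq}
G\leq G_0+\cD Q^+(G,G)+\cL G,\qquad\cL g=2\cD\big(A\,Q^+(M,g)\big),
\end{equation}
where $G_0=(f(0,x-t\bar v,v)-AM)_++\cD Q^+(AM,AM)$. The cloud contributes at most $C(T+V_1^{-2})$ to $\|G_0\|$. The beams contribute at most $C\sum_jV_j^{-4\delta}$ by (\ref{mV}), and the seed at most $CV_n^{-1}u_n^4$. So $\|G_0\|=o(1)$.

\medskip
\textbf{STEP 1.} \emph{The quadratic term.} For $y\in\R^2$ we have $|y|^{-1}=\frac12\int_{S^1}\delta_0(e\cdot y)\,de$, with $\delta_0$ the Dirac mass. For each unit vector $e$, the variable $e\cdot\bar\sigma$ is uniform on $[-1,1]$. It follows that $\int|y+\bar\sigma|^{-1}d\sigma\leq\pi/2$ for every $y$, and hence
\begin{equation}\label{disc}
\int\frac{|v-v_*|}{|\bar v'|}\,d\sigma\leq\pi .
\end{equation}
Let $N(v)=\sup_{t,x}m(W)G$. In a collision, the outgoing weight $m(W)$ is at most $C$ times the larger incoming weight, and the smaller incoming weight is at least $c\langle x\rangle^2$. Thus
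\[
m(W)Q^+(G,G)\leq C\langle x\rangle^{-2}Q^+(N,N).
\]
Since $W$ does not increase along characteristics, integration along them gives $m(W)\cD Q^+(G,G)\leq C|\bar v|^{-1}Q^+(N,N)$. By (\ref{weak}) and (\ref{disc}),
\begin{equation}\label{quad}
\|\cD Q^+(G,G)\|\leq C\|G\|^2 .
\end{equation}

\medskip
\textbf{STEP 2.} \emph{Parts of the linear term.} By (\ref{cloud}), $\nu\geq(|v|-1)(A-CT)$ for $|v|>2$. So $A\leq\nu/(|v|-1)+CT\one_{|x|\leq R_1}$ for such $v$. A characteristic spends a time at most $2R_1/|\bar v|$ in $\{|x|\leq R_1\}$. Therefore
\begin{equation}\label{kappa}
\kappa(v):=\sup_{t,x}\cD A\leq\min\Big\{T,\ \frac{\one_{|v|>2}}{|v|-1}+\frac{CT}{|\bar v|}\Big\}.
\end{equation}
In $\cL g$, let $v$ denote the incoming velocity of $g$ and $v'$ the outgoing velocity. Then $|v_*|\leq1$ and $|v'|\leq|v|+1$. Put
\[
q(v,v')=\sup_{t\leq T,\,|x|\leq R_1}\frac{m(W(t,x,v'))}{m(W(t,x,v))},
\]
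which is at most $C$ for these collisions. If $\cL_E$ is the part of $\cL$ that comes from collisions with $(v,v')\in E$, then (\ref{weak}) gives
\begin{equation}\label{LE}
\|\cL_E\|\leq\sup_v\ 2\iint\one_E\,|v-v_*|\,\kappa(v')\,q(v,v')\,M(v_*)\,d\sigma dv_* .
\end{equation}
Let $L=T^{-1/2}$. The collisions with $|v|\leq L$ contribute at most $CLT=o(1)$. For $|v|\geq L$, the term $CT/|\bar v'|$ in (\ref{kappa}) contributes at most $CT$, by (\ref{disc}). For the other term, (\ref{cold}) gives
\[
|v-v_*|\frac{\one_{|v'|>2}}{|v'|-1}\leq\frac C\gamma .
\]
Recall that $\gamma$ has density $2\gamma$. We conclude that $\|\cL\|\leq C$, and that for any $\gamma_0>0$
\begin{equation}\label{smallgamma}
\text{the collisions with $\gamma\leq\gamma_0$ contribute at most $C\gamma_0+o(1)$.}
\end{equation}

Next write $\cL=\cL_0+\cL_1$, where $\cL_0$ comes from $|v'-v|\leq1$. For $|v|\geq L$ this event has probability $|v-v_*|^{-2}\leq CL^{-2}$, and on it $\gamma\geq1/2$. Hence $\|\cL_0\|=o(1)$. By (\ref{carleman}), for $g\geq0$,
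\begin{equation}\label{L1}
\cL_1g(t,x,v')\leq C\int_0^tA(x-\tau\bar v')\int_{|v|\geq|v'|-1}g(t-\tau,x-\tau\bar v',v)\,dvd\tau .
\end{equation}

\medskip
\textbf{STEP 3.} \emph{Contraction outside the shells.} Let $I_j=\{P_j/2\leq|v|\leq P_j^3\}$ and $I=\bigcup_{j=1}^nI_j$. Fix $\gamma_0$ so small that $\theta_1=4/(4+\delta)+C\gamma_0<1$, with $C$ as in (\ref{smallgamma}). Suppose that $|v|\geq L$ and $v\notin I$. For large $V_1$, the weight $m$ is then a multiple of $r^{3+\delta}$ on $[\gamma_0|v|/2,\,2|v|]$. For $\gamma\geq\gamma_0$, (\ref{cold}) yields
\[
q(v,v')\leq(1+o(1))\gamma^{3+\delta},\qquad\frac{|v-v_*|}{|v'|-1}\leq\frac{1+o(1)}\gamma .
\]
Since $2\int_0^1\gamma^{2+\delta}\,2\gamma\,d\gamma=4/(4+\delta)$, we deduce from (\ref{LE}) that
\begin{equation}\label{contract}
\|\cL_1(\one_{I^c}G)\|\leq\theta_1\|G\|+o(1).
\end{equation}

\medskip
\textbf{STEP 4.} \emph{The shells.} We first claim that
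\begin{equation}\label{tail}
\sup_t\iint_{|v|\geq P_j/4}F\,dxdv\leq CP_j^{-39}\qquad(1\leq j\leq n).
\end{equation}
Let $e_0=P_j^2/16$. Take $\Phi(e)=e^{20}$ for $e\leq e_0$, and continue it as an affine $C^1$ function. Lemma \ref{povzner} applies with constants independent of $j$, by (\ref{conseq}). Moreover $\Phi(e)\leq\min\{e^{20},20e_0^{19}e\}$. We use the first bound for the cloud and for the beams $B_i$ with $i<j$. We use the second for the other beams and the seed, whose total energy is at most $CV_j^{-1/2}$. This gives
\[
\iint F(t)\Phi(\jv^2)\,dxdv\leq CV_{j-1}^{40}+Ce_0^{19}V_j^{-1/2}.
\]
Dividing by $e_0^{20}$ and noting that $V_{j-1}^{40}=V_j^{10\delta}\leq P_j$, we obtain (\ref{tail}).

Put $Z=G_0+\cD Q^+(G,G)+\cL_0G$, so that $\|Z\|\leq C\|G\|^2+o(1)$. By (\ref{Gineq}), $G\leq Z+\cL_1G$. Using this inequality a second time on $I$, we get
\begin{equation}\label{twice}
G\leq Z+\cL_1(\one_{I^c}G)+\cL_1(\one_IZ)+\cL_1(\one_I\cL_1G).
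\end{equation}
Only the last term remains to be estimated. We split each $\one_{I_j}\cL_1G$ into three parts.

In the first part the incoming speed exceeds $P_j^4$. Then $\gamma\leq2/P_1$, so by (\ref{smallgamma}) the sum of these parts over $j$ has norm $o(1)$.

In the second part the incoming speed is at most $P_j^4$ and the flight time is $\tau\leq P_j^{-5}$. We may replace $\kappa$ by $P_j^{-5}$ in (\ref{LE}). The norm is at most $CP_j^{-1}$, and the sum over $j$ is again $o(1)$.

Call the third part $G_j$. In it the incoming speed is at most $P_j^4\leq V_n$, and the collision takes place in $|x|\leq R_1$, so that $G\leq CF$ there. By (\ref{L1}),
\[
G_j(t,x,v')\leq C\one_{I_j}(v')\int_{P_j^{-5}\leq\tau\leq t}\int_{|v|\geq P_j/4}F(t-\tau,x-\tau\bar v',v)\,dvd\tau .
\]
We integrate in $v'$ and change variables from $\bar v'$ to $x-\tau\bar v'$. The Jacobian is $\tau^2$, and $v_3'$ ranges over an interval of length $2P_j^3$. By (\ref{tail}),
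\[
\sup_{t,x}\int G_j\,dv'\leq CP_j^3\,P_j^5\,P_j^{-39}=CP_j^{-31}.
\]
Hence $\cL_1G_j\leq CP_j^{-31}$ by (\ref{L1}). This function is supported where $W\leq CP_j^3$. Consequently $\|\cL_1G_j\|\leq CP_j^{-31}P_j^9P_j^{12}=CP_j^{-10}$.

Altogether $\|\cL_1(\one_I\cL_1G)\|=o(1)$. The lemma follows from (\ref{twice}) and (\ref{contract}). \qed

\subsection{The pointwise bound: Proof of Lemma \ref{pointwise}}

The argument is Carleman's \cite{Ca}. Let $X=\sup_{t\leq T',x,v}\jv^sf$. To produce the velocity $v$, one of the two incoming speeds must be at least $|v|/\sqrt2$. Hence $Q^+(f,f)(v)\leq2Q^+(g,f)(v)$, where $g(v_1)=f(v_1)\one_{|v_1|\geq|v|/\sqrt2}$. Since $s>2$, the integral of $f$ over any plane is at most $CX$. By (\ref{carleman}) and (\ref{conseq}),
\[
Q^+(f,f)(v)\leq CX\int\frac{g(v_1)}{|v-v_1|}\,dv_1\leq CX\|g\|_{L^\infty}^{1/3}\|g\|_{L^1}^{2/3}\leq CX^{4/3}\jv^{-s}.
\]
Also $\jv^sf(0)\leq C$. Thus (\ref{fineq}) gives $X\leq C+CTX^{4/3}$, and we conclude by continuity in $T'$. \qed

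\section{Solutions without a Seed}

Let $F^n$ be the solution with datum $F_0^n$. We show that it has almost no particles of speed comparable to $u_j$.

\begin{prop}\label{quiet}
If $T$ is small and $V_1$ is large, then for $2\leq j\leq n$ and $t\leq T$,
\[
\iint_{u_j\leq|v|\leq u_j/\eta}F^n(t)\,dxdv\leq Ce^{-\Lambda_j}.
\]
\end{prop}

\begin{proof}
Let $H_n$ be the Gaussian solution with datum $B_n$. By (\ref{local}) and Galilean invariance, it exists on $[0,T]$ and
\begin{equation}\label{beam}
H_n\leq C\rho_n\exp\{-|x-x_n-t\bar U_n|^2-|v-U_n|^2\}.
\end{equation}
We claim that, for $n\geq2$,
\begin{equation}\label{superpose}
\sup_{t\leq T}\|F^n-F^{n-1}-H_n\|_{L^1_{x,v}}\leq e^{-\Lambda_n}.
\end{equation}
We apply Lemma \ref{stab} with $F=F^n$, $\bar F=F^{n-1}+H_n$ and $\lambda=\Lambda_n$. By conservation of mass and energy, $\iint F\varphi=\iint\bar F\varphi$. From (\ref{up1}), (\ref{up2}) and (\ref{beam}),
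\[
\Gamma\leq C\Lambda_n^{-2}\big(\Lambda_n^3+V_{n-1}^6+\rho_nV_n^3\big)\leq C\Lambda_n .
\]
The error $S$ consists of the collisions between $F^{n-1}$ and $H_n$. Hence
\begin{equation}\label{error}
\iint|S|\varphi\,dxdv\leq CV_n^3\int\Big(\int\jv^3F^{n-1}dv\Big)\Big(\int\langle v-U_n\rangle^3H_n\,dv\Big)dx .
\end{equation}
Both factors in the integrand are bounded by $CV_n$, uniformly in $x$.

Let $b=R_1+10-14a_n$, and let $x^1$ and $v^1$ denote first components. At $t=0$, the function $F^{n-1}$ is supported in $x^1\leq b-a_n$, and $H_n$ in $x^1\geq b+a_n$. Let $\zeta$ be the function of $x^1-b-w_nt/2$ that vanishes on $(-\infty,-a_n]$, equals $1$ on $[0,\infty)$, and is affine in between. Local conservation of mass and (\ref{up2}) give
\[
\frac d{dt}\iint\zeta F^{n-1}\leq a_n^{-1}\iint\Big(v^1-\frac{w_n}2\Big)_+F^{n-1}\leq CV_ne^{-cw_n^2/V_{n-1}^2}.
\]
This bounds the mass of $F^{n-1}$ in the half-plane $x^1\geq b+w_nt/2$. In the same way, by (\ref{beam}), the mass of $H_n$ in the complementary half-plane is at most $CV_ne^{-cw_n^2}$. By the Cauchy--Schwarz inequality and the Gaussian bounds, the third moments in (\ref{error}) obey estimates of the same form on these half-planes. Since $w_n^2/V_{n-1}^2=\Lambda_nV_n^{\delta/2}$, we obtain
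\[
\iint|S|\varphi\,dxdv\leq V_n^C\exp\{-c\Lambda_nV_n^{\delta/2}\}.
\]
The amplification factor in Lemma \ref{stab} is only $e^{C\Lambda_n}$. So (\ref{superpose}) holds for large $V_1$.

By (\ref{superpose}), $F^n$ differs from $F^{j-1}+\sum_{i=j}^nH_i$ by at most $Ce^{-\Lambda_j}$ in $L^1$. In the shell $u_j\leq|v|\leq u_j/\eta$, the mass of $F^{j-1}$ is at most $CV_je^{-cu_j^2/V_{j-1}^2}$ by (\ref{up2}). The mass of $H_i$ there is at most $Ce^{-V_i^2}$ by (\ref{beam}). The sum of these is smaller than $e^{-\Lambda_j}$.
\end{proof}

\section{Solutions with a Seed}

In this section $F$ is the solution with datum $F_0^n+S_n$. For large $u$ let
\[
\Omega_u=\{u\leq|v|\leq u/\eta,\ |v_3|\geq\eta|v|\}.
\]
We count the collisions of these particles with much slower ones by
\[
\cC_u(t)=\int_0^t\int_{|x|\leq R_2}\int_{\Omega_u}\int_{|v_*|\leq\eta^2u/8}|v-v_*|F(v)F(v_*)\,dv_*dvdxdt',
\]
and we set $\cC_u(t)=0$ for $t\leq0$. The following lower bound does not depend on $n$.

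\begin{prop}\label{loud}
If $\varepsilon$ in Proposition \ref{upper} is small and $V_1$ is large, then
\[
\cC_{u_j}(1/w_j)\geq1/V_j\qquad\text{for all }1\leq j\leq n .
\]
\end{prop}

The proof uses two lemmas, in which all times are assumed to lie in $[0,T]$. The first says that these collisions send particles to every point of the disc $|y|\leq R_2$. Put
\[
\Omega_u'=\{|\bar v|\leq\eta^2u/8,\ |v_3|\geq\eta u/4,\ |v|\leq2u/\eta\},\qquad\tau_u=\frac{16R_2}{\eta^2u}.
\]

\begin{lemma}\label{spread}
For $u\geq1$ and almost every $(t,y)$ with $|y|\leq R_2$,
\begin{equation}\label{spread1}
\int_{\Omega_u'}F(t,y,v)\,dv\geq c\big[\cC_u(t-\tau_u)-\cC_u(t-2\tau_u)\big].
\end{equation}
Consequently, along almost every line $y(t')$ with any given velocity that stays in $|y|\leq R_2$ for $0\leq t'\leq t+2\tau_u$,
\begin{equation}\label{spread2}
\int_0^{t+2\tau_u}\!\!\int_{\Omega_u'}F(t',y(t'),v)\,dvdt'\geq\frac cu\,\cC_u(t).
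\end{equation}
\end{lemma}

The second lemma gives the yield of a cascade.

\begin{lemma}\label{cascade}
If $\varepsilon$ is small, there is $u_*$ with the following property. Let $k\geq1$, $u_*\leq u\leq\eta^2V/4$ and $\cC_V(t)\geq V^{-k}$. Then
\[
\cC_u\Big(t+C_k\frac{\log V}u\Big)\geq c\Big(\frac Vu\Big)^\alpha\cC_V(t).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{loud}]
Fix $j\leq n$ and write $V=V_j$, $u=u_j$, $w=w_j$. We take $V_1$ so large that $u_1\geq u_*$ and $1/w_1\leq T$.

We first estimate the number of collisions suffered by the $j$-th beam. Its velocities lie in $\Omega_V$, and its free trajectories stay in $|x|\leq R_2$ up to time $1/w$. Along them split $\nu=\nu_1+\nu_2$, where $\nu_1$ comes from the partners with $|v_*|\leq\eta^2V/8$. By (\ref{up1}), $\nu_2\leq C/V$. Hence the first term of (\ref{duhamel}) gives, for $t'\leq1/w$,
\[
\cC_V(t')\geq\frac12\iint B_j(x,v)\Big(1-\exp\Big\{-\int_0^{t'}\nu_1(t'',x+t''\bar v,v)\,dt''\Big\}\Big)dxdv .
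\]
Now $\nu_1\geq V\int_{\Omega_u'}F\,dv_*$. So (\ref{spread2}) applies to almost every trajectory of the beam, and
\[
\cC_V(t+2\tau_u)\geq c\rho_ja_j^2\min\Big\{1,\ \frac Vu\,\cC_u(t)\Big\}\qquad\text{if }t+2\tau_u\leq1/w .
\]
We combine this with Lemma \ref{cascade}. By (\ref{param}),
\[
c\rho_ja_j^2\Big(\frac Vu\Big)^{1+\alpha}\geq ca_j^2V^{2\delta}\geq V^\delta .
\]
Thus, with $\Delta=Cu^{-1}\log V$,
\begin{equation}\label{loop}
\cC_u(t+\Delta)\geq V^\delta\min\{V^{-1},\,\cC_u(t)\}\qquad\text{if }\cC_u(t)\geq V^{-2p}\text{ and }t+\Delta\leq1/w .
\end{equation}

We now argue by downward induction on $j$. We claim that
\begin{equation}\label{start}
\cC_u(Cu^{-1}\log V)\geq V^{-2p}.
\end{equation}
For $j=n$, the seed has its velocities in $\Omega_u$ and lies in the cloud. By (\ref{up3}), a fixed fraction of it survives up to time $1/u$ and collides at a rate at least $cu$. So $\cC_u(1/u)\geq c/V$, which gives (\ref{start}). For $j<n$, the induction hypothesis says that $\cC_{u_{j+1}}(1/w_{j+1})\geq V_{j+1}^{-1}=V^{-p}$. Lemma \ref{cascade}, applied from the speed $u_{j+1}$ down to the speed $u$, gives (\ref{start}), since $1/w_{j+1}\leq1/u$ and $\log u_{j+1}\leq p\log V$.

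Starting from (\ref{start}), we apply (\ref{loop}) at most $1+2p/\delta$ times and reach $\cC_u\geq1/V$. The total time is at most $Cu^{-1}\log V$. This is less than $1/w$ for large $V_1$, because $u/w=V^\delta$.
\end{proof}

\subsection{Spreading: Proof of Lemma \ref{spread}}

Consider a collision with $v\in\Omega_u$ and $|v_*|\leq\eta^2u/8$. The velocity $v'$ is uniform on the sphere with diameter $[v_*,v]$. The projection of this sphere is the disc with center $(\bar v+\bar v_*)/2$ and radius $|v-v_*|/2$. Since $|\bar v|\leq(1-\eta^2/2)|v|$, this disc contains $\{|\xi|\leq\eta^2u/8\}$. Of the two points of the sphere above such a $\xi$, one satisfies $|v_3'|\geq|v_3+v_{*3}|/2\geq\eta u/4$, and so belongs to $\Omega_u'$. On the event $v'\in\Omega_u'$, the variable $\bar v'$ therefore has a density at least $(\pi|v-v_*|^2)^{-1}\geq cu^{-2}$ on $\{|\xi|\leq\eta^2u/8\}$.

In (\ref{duhamel}) at the point $(t,y,v')$, keep only these collisions and the flight times $\tau_u\leq\tau\leq2\tau_u$. By (\ref{up3}), the exponential factor is at least $c$. Integrate over $v'\in\Omega_u'$ and change variables from $\bar v'$ to $x=y-\tau\bar v'$. Every $x$ with $|x|\leq R_2$ is reached, because $|y-x|/\tau\leq\eta^2u/8$. The Jacobian factor $\tau^{-2}\geq cu^2$ cancels the factor $u^{-2}$ above. This proves (\ref{spread1}).

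The integral of the bracket in (\ref{spread1}) from time $0$ to time $t+2\tau_u$ equals $\int_t^{t+\tau_u}\cC_u\geq\tau_u\cC_u(t)$. This proves (\ref{spread2}). \qed

\subsection{Multiplication: Proof of Lemma \ref{cascade}}

With $\phi$ as in Lemma \ref{onestep}, define
\[
J_r(t)=\int_0^t\!\int\!\int_{r\leq|v|\leq2V/\eta,\ |v_3|\geq\eta|v|}|v|^{1+\alpha}\phi\Big(x,\frac v{|v|}\Big)F\,dvdxdt' .
\]
On the support of $\phi$ we have $|x|\leq R+4$, so that $F\geq(1-\varepsilon)M$ there. Let $\tau=1/(\eta u)$. We claim that
\begin{equation}\label{generation}
J_u(t'+\tau)\geq\theta J_{u/\eta}(t') .
\end{equation}
Insert (\ref{duhamel}) into the left-hand side. For $|x|\leq R+4$ use
\[
Q^+(F,F)\geq2(1-\varepsilon)Q^+(M,F\one_{|v|\geq u}).
\]
Keep only the collisions before time $t'$ of the particles counted in $J_{u/\eta}$, with $\sigma\in\Sigma$, followed by flights of length $\ell\leq1/\eta$. By (\ref{cold}), for large $u$ the outgoing velocity satisfies $\eta|v|\leq|v'|\leq|v|$ and $|v_3'|\geq\eta|v'|$. The flight takes a time $\ell/|v'|\leq\tau$. By (\ref{weak}) and (\ref{up3}), $J_u(t'+\tau)$ is at least the integral defining $J_{u/\eta}(t')$, with $\phi$ replaced on its support by
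\[
2(1-\varepsilon)\int M(v_*)\frac{|v-v_*|}{|v|}\int_\Sigma\int_0^{1/\eta}\frac{|v'|^\alpha}{|v|^\alpha}\,e^{-(1+\varepsilon)(1+1/|v'|)\ell}\,\phi\Big(x+\ell\frac{\bar v'}{|v'|},\frac{v'}{|v'|}\Big)d\ell d\sigma dv_* .
\]
As $\varepsilon\to0$ and $u\to\infty$, this expression converges uniformly to the left-hand side of (\ref{subsol}), again by (\ref{cold}). It is therefore at least $\theta\phi$ for small $\varepsilon$ and $u\geq u_*$. This proves (\ref{generation}).

The difference $J_u-J_{u/\eta}$ involves only velocities in $\Omega_u$, at points where $F\geq(1-\varepsilon)M$. Hence $J_u-J_{u/\eta}\leq Cu^\alpha\cC_u$. Writing $J=J_{u/\eta}$, we get
\begin{equation}\label{renewal}
J(t'+\tau)\geq\theta J(t')-Cu^\alpha\cC_u(t'+\tau).
\end{equation}
By (\ref{up1}), $J\leq CV$ at all times. On the other hand, the velocities in $\Omega_V'$ are counted in $J$, and $\phi\geq1$ for $|x|\leq1$. So (\ref{spread2}), applied at speed $V$ to the fixed points $|y|\leq1$, gives
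\[
J_*:=J(t+2\tau_V)\geq cV^\alpha\cC_V(t)\geq cV^{-k}.
\]
Suppose that $Cu^\alpha\cC_u(t+2\tau_V+i\tau)\leq\frac{\theta-1}2J_*$ for some integer $i$. Since $J$ and $\cC_u$ are non-decreasing, (\ref{renewal}) implies
\[
J(t+2\tau_V+i\tau)\geq\Big(\frac{1+\theta}2\Big)^iJ_* .
\]
This contradicts $J\leq CV$ if $i\geq C_k\log V$. For such $i$ we therefore have $\cC_u(t+2\tau_V+i\tau)\geq cu^{-\alpha}J_*$, which is the assertion. \qed

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of part \textup{(i)}]
The parameters are fixed in the following order: $R,\theta,\eta$ by Lemma \ref{onestep}, then $\varepsilon$ and $u_*$ by Lemma \ref{cascade}, then $T$, and finally $V_1$. Propositions \ref{upper}, \ref{quiet} and \ref{loud} then hold for all $n$.

Consider either sequence of approximate solutions, with data $F_0^n$ or $F_0^n+S_n$. By (\ref{up1}) and (\ref{carleman}), both $F$ and $\cT F$ are uniformly bounded on bounded sets of velocities. Also $\cT F$ is bounded in $L^\infty_tL^1_{x,v}$. Lemma \ref{povzner} with $\Phi(e)=e^{s/2}$ bounds $\iint\jv^sF$, and $\iint W^2F$ does not increase. Hence a subsequence converges weakly in $L^1_{x,v}$ for every $t\in[0,T]$, and the total mass, momentum and energy converge with it.

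We use the averaging lemma \cite{GLPS}: if $F$ and $\cT F$ are bounded in $L^2_{\rm loc}$, then $\int Fh(v)\,dv$ is relatively compact in $L^2_{\rm loc}$ for every $h\in C_c(\R^3)$. For such $h$,
\[
\int Q(F,F)h\,dv=\iint\Psi(v,v_*)F(v)F(v_*)\,dvdv_*,
\]
where $\Psi$ is continuous and $|\Psi|\leq C_h\jv\langle v_*\rangle$. The contribution of large velocities is uniformly small by (\ref{up1}). On bounded sets, $\Psi$ is a uniform limit of finite sums of products. So the collision term passes to the limit, and the limit solves (\ref{B}) with datum $F_0$. It inherits (\ref{up1}) and the conservation laws. It belongs to $C([0,T];L^1_{x,v})$, because its collision term is integrable.

Let $F^\flat$ be a limit of the solutions without a seed, and $F^\sharp$ a limit of those with a seed. For $j\geq2$ put
\[
K_j=\{0\leq t\leq1/w_j,\ |x|\leq R_2,\ u_j\leq|v|\leq u_j/\eta\}.
\]
On $K_j$ we have $\nu\leq V_j$ by (\ref{up3}). Hence Proposition \ref{loud} shows that each seeded solution with $n\geq j$ has integral at least $V_j^{-2}$ over $K_j$. Passing to the limit here and in Proposition \ref{quiet}, we obtain
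\[
\int_{K_j}F^\sharp\geq V_j^{-2},\qquad\int_{K_j}F^\flat\leq Ce^{-V_j^{5\delta}}.
\]
The first quantity is larger than the second for all large $j$. Since $1/w_j\to0$, the two solutions differ on every interval $(0,t)$.
\end{proof}

\begin{proof}[Proof of part \textup{(ii)}]
Let $\bar F$ be a solution with $\int_0^T\sup_x\int\jv^3\bar F\,dvdt<\infty$. Its gain and loss terms are integrable against $\jv^2$, so it conserves mass and energy. Any other solution $F$ with the same datum conserves mass and has no more energy. Lemma \ref{stab} with $\lambda=1$ and $S=0$ gives $F=\bar F$.
\end{proof}

\end{document}
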